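\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ls}{\lessapprox}

\begin{document}

\title[Partial regularity with a discontinuous viscosity]{Partial regularity for the 3D Navier-Stokes equations with a discontinuous transported viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study three-dimensional incompressible flows whose viscosity is carried by the fluid and is merely measurable. We prove a Caffarelli-Kohn-Nirenberg theorem for them: outside a closed set of zero one-dimensional parabolic measure, the velocity of a suitable weak solution is locally in $L^\infty_tH^1_x$. The ratio of the viscosities is arbitrary, and interfaces need no regularity. Suitable weak solutions exist for all data of finite energy.

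AMS: 35Q35, 35B65, 76D03
\end{abstract}

\section{Introduction}

Two liquids, such as water and a silicone oil, can have almost the same density and viscosities that differ by orders of magnitude. If surface tension and diffusion are neglected, each particle of their mixture keeps its viscosity, and the motion is governed by
\begin{equation}\label{ns}
\left\{\begin{array}{l}
\partial_t\mu+\dv(\mu u)=0,\\
\partial_tu+\dv(u\otimes u)-\dv(2\mu Du)+\nabla p=0,\\
\dv u=0.
\end{array}\right.
\end{equation}
The unknowns are the viscosity $\mu$, the velocity $u$ and the pressure $p$, and $Du$ is the symmetric part of $\nabla u$. The density is normalized to one. We assume only that $\mu$ is measurable and that, for some $\Lambda\ge1$ of any size,
\begin{equation}\label{bounds}
\Lambda^{-1}\le\mu\le\Lambda .
\end{equation}

Global weak solutions for fluids with a transported viscosity, and a variable density as well, were constructed by Lions \cite{Lions}, who raised the question of their regularity \cite[pp.~31--32]{Lions}. The answers in the literature require $\mu$ to be nearly constant or to have some smoothness. Desjardins \cite{Des} propagated $H^1$ regularity in two dimensions when $\mu$ is close to a constant in $L^\infty$, and the same hypothesis appears in \cite{PZ,GG,PW}. Liao and Zimmermann \cite{LZ} allowed large jumps in the planar system \eqref{ns}, across regular interfaces and for small data. In three dimensions, \cite{HW,HLL} give global strong solutions when $\nabla\mu_0\in L^q$, $q>3$, and the velocity is small.

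For large three-dimensional flows, the natural question is that of partial regularity. We call $(\mu,u,p)$ a \emph{suitable weak solution} in an open set $\mathcal O\subset\R^3\times\R$ if \eqref{bounds} holds, $u\in L^\infty_tL^2_x\cap L^2_tH^1_x$ and $p\in L^{3/2}$ locally in $\mathcal O$, and both \eqref{ns} and
\begin{equation}\label{lei}
\partial_t\frac{|u|^2}2+\dv\Big(\Big(\frac{|u|^2}2+p\Big)u-2\mu(Du)u\Big)+2\mu|Du|^2\le0
\end{equation}
hold in the sense of distributions. Let $Q_r(x,t)=B_r(x)\times(t-r^2,t+r^2)$, and let $\mathcal P^1$ be the one-dimensional Hausdorff measure built on these cylinders. Following work of Scheffer, Caffarelli, Kohn and Nirenberg \cite{CKN} proved the next theorem; see also \cite{Lin,LS}.

\begin{theorem}\label{ckn}
If $\mu$ is constant, the velocity of a suitable weak solution is locally bounded outside a relatively closed set of zero $\mathcal P^1$ measure.
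\end{theorem}

Its proofs rely on the heat kernel or on the smoothness of solutions of the Stokes system. Neither is available under \eqref{bounds}. Indeed, linear parabolic systems with coefficients that are measurable in space and time can develop singularities from smooth data, even in the plane \cite{Mooney}. To our knowledge, no analogue of Theorem \ref{ckn} was known for a discontinuous viscosity, even one with small jumps.

System \eqref{ns} is invariant under the scaling
\[
(\mu,u,p)\mapsto\big(\mu(rx,r^2t),\,ru(rx,r^2t),\,r^2p(rx,r^2t)\big).
\]
The space $L^\infty_tH^1_x$ of Leray's strong solutions is half a derivative better than critical. We call a point \emph{regular} if $\nabla u\in L^\infty_tL^2_x$ in some cylinder centered there, and \emph{singular} otherwise. The singular set $S$ is relatively closed. Our main result is the following.

\begin{theorem}\label{main}
For every $\Lambda$, every suitable weak solution of \eqref{ns} satisfies $\mathcal P^1(S)=0$. More precisely, there is $\varepsilon_1=\varepsilon_1(\Lambda)>0$ such that $(x,t)$ is regular whenever
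\begin{equation}\label{crit}
\limsup_{r\to0}\frac1r\iint_{Q_r(x,t)}|\nabla u|^2<\varepsilon_1 .
\end{equation}
\end{theorem}

It rests on a criterion at a single scale.

\begin{theorem}\label{eps}
There is $\varepsilon=\varepsilon(\Lambda)>0$ with the following property. If a suitable weak solution in $Q_1=Q_1(0,0)$ satisfies
\[
\sup_{|t|<1}\int_{B_1}|u|^2+\iint_{Q_1}|\nabla u|^2\le\varepsilon,\qquad \iint_{Q_1}|p|^{3/2}\le1,
\]
then $\|\nabla u(t)\|_{L^2(B_{1/2})}\le1$ for all $|t|<\frac12$.
\end{theorem}

The strategy comes from Craig, Huang and Wang \cite{CHW}, who proved a Fujita-Kato theorem for fluids of variable density by energy methods. They regard the velocity as a solution of a linear problem with frozen coefficients. They interpolate between its $L^2$ and $H^1$ estimates, which need no smoothness of the density, and they close a bootstrap on a norm of $\nabla u$. We carry out this program locally. On a time interval of length $h$ we assume that the mean dissipation in a ball is at most $1$. We split $u$ into a part controlled by the $H^1$ estimate of a linear problem and a remainder controlled by the $L^2$ estimate. This is the splitting of real interpolation at the scale $\sqrt h$. It returns a better bound on a shorter interval and in a slightly smaller ball.

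The obstacle is that a measurable viscosity destroys the $H^1$ estimate. Testing with the material derivative produces $\int|\nabla u|^3$, whereas the Stokes system with a measurable coefficient controls $\nabla u$ in $L^q$ only for $q$ slightly above $2$. We therefore freeze the viscosity in Lagrangian coordinates. By an estimate of Crippa and De Lellis \cite{CDL}, the flow agrees outside a small set with a bi-Lipschitz map close to the identity. In the coordinates given by this map, $\mu$ is independent of time outside the small set. The gain of integrability of Meyers \cite{Meyers} makes that set harmless.

Two further devices are borrowed. We absorb the harmonic part of the pressure into the velocity, as Wolf does in \cite{Wolf}. We apply the local energy inequality to a difference of two fields, as in \cite{LR,JS}.

\medskip
\noindent{\it Remarks.} Near a regular point $u\in L^\infty_tL^6_x$. For constant $\mu$, Serrin's theorem \cite{Serrin} then makes $u$ bounded, so Theorem \ref{main} contains Theorem \ref{ckn}. For general $\mu$, the space $H^1$ cannot be replaced by $H^{1+s}$ with $s>0$. This is shown by the steady shear flows $\mu=\mu(x_2)$, $u=(\int_0^{x_2}\mu^{-1},0,0)$, $p=0$. We do not know whether $u$ is bounded near every regular point, and we make no claim about uniqueness.

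The restriction to constant density cannot be dropped. Proposition \ref{density} shows that Theorem \ref{main} fails for densities arbitrarily close to $1$.

Theorem \ref{main} applies to the Cauchy problem with arbitrary data of finite energy. The method also gives global regularity for small data in a critical Morrey space, which contains $\dot H^{1/2}$, $L^3$ and $L^{3,\infty}$.

\begin{theorem}\label{cauchy}
Let $\mu_0$ satisfy \eqref{bounds} and let $u_0\in L^2(\R^3)$ be divergence free. Then \eqref{ns} has a suitable weak solution in $\R^3\times(0,\infty)$ with these initial data. There is $\varepsilon_2=\varepsilon_2(\Lambda)>0$ such that, if
\begin{equation}\label{morrey}
\sup_{x\in\R^3,\ r>0}\frac1r\int_{B_r(x)}|u_0|^2\le\varepsilon_2,
\end{equation}
then this solution has no singular point.
\end{theorem}

Section 2 fixes the notation and collects the auxiliary lemmas. Theorem \ref{eps} is proved in Section 3. Section 4 contains the proofs of Theorems \ref{main} and \ref{cauchy}, and the example with variable density.

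\section{Notation and auxiliary lemmas}

Constants $C$ depend only on $\Lambda$. We write $\|\cdot\|_q$ for the norm of $L^q(\R^3)$. The spaces $L^2_\sigma$ and $H^1_\sigma$ consist of the divergence free fields in $L^2(\R^3)$ and $H^1(\R^3)$, and $\PP$ is the Leray projector. We always choose the representatives of $u$ and $\mu$ that are weakly continuous in time.

A measurable function $\nu:\R^3\to[\Lambda^{-1},\Lambda]$ is called \emph{admissible}. For such $\nu$ and $v\in H^1_\sigma$ we put
\[
N(\nu,v)=\|\sqrt{2\nu}\,Dv\|_2 .
\]
Since $2\|Dv\|_2^2=\|\nabla v\|_2^2$, we have $\Lambda^{-1/2}\|\nabla v\|_2\le N(\nu,v)\le\Lambda^{1/2}\|\nabla v\|_2$.

The first lemma follows from a Sobolev extension, a cut-off, and Bogovskii's operator in the annulus $B_{2R}\setminus\overline B_R$; see \cite[Chapter III]{Galdi}.

\begin{lemma}\label{ext}
For $\frac12\le R\le1$ there is a linear extension operator $\mathcal E_R$ from the divergence free fields of $H^1(B_R)$ to $H^1_\sigma$, whose norm is bounded independently of $R$.
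\end{lemma}

The next lemma is Meyers' estimate \cite{Meyers} for the Stokes system.

\begin{lemma}\label{meyers}
There is $q=q(\Lambda)\in(2,4]$ with the following property. Let $\nu$ be admissible, $v\in H^1_\sigma$ and $f\in L^2_\sigma$, and suppose that $\int2\nu Dv:Dw=\int f\cdot w$ for all $w\in H^1_\sigma$. Then
\[
\|\nabla v\|_q\le C\|\nabla v\|_2^{1-3\kappa}\|f\|_2^{3\kappa},\qquad \kappa=\tfrac12-\tfrac1q .
\]
\end{lemma}

\begin{proof}
Let $T$ be the orthogonal projection of the symmetric matrix fields in $L^2$ onto the closure of $\{Dw:w\in H^1_\sigma\}$. It is a Fourier multiplier with a smooth symbol of degree zero, so it is bounded on $L^4$. By the Riesz-Thorin theorem, its norm on $L^q$ tends to $1$ as $q\downarrow2$. Fix $q$ such that $(1-\Lambda^{-2})\|T\|_{L^q\to L^q}<1$.

The equation says that $F=T(2\nu Dv)$ equals $Dw_0$, where $-\Delta w_0=2f$. Hence $\|F\|_2\le C\|\nabla v\|_2$ and $\|\nabla F\|_2\le C\|f\|_2$. Moreover,
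\[
Dv=T\big((1-\nu/\Lambda)Dv\big)+F/(2\Lambda).
\]
The Neumann series for this equation converges in $L^2$ and in $L^q$, so $\|Dv\|_q\le C\|F\|_q$. The inequalities of Korn and Gagliardo-Nirenberg finish the proof.
\end{proof}

We use the following facts from DiPerna and Lions \cite{DL}. Let $I=[s,s+h]$ and $b\in L^2(I;H^1_\sigma)$. There is a flow of measure preserving maps $X_\tau$, with $X_s=\mathrm{id}$, such that $\tau\mapsto X_\tau(y)$ is an integral curve of $b$ for almost every $y$. If $g\in L^1(I;L^2)$, a weakly continuous solution $\theta\in L^\infty(I;L^2)$ of $\partial_t\theta+\dv(\theta b)=g$ satisfies, for every $\tau\in I$ and almost every $y$,
\begin{equation}\label{duhamel}
\theta(X_\tau(y),\tau)=\theta(y,s)+\int_s^\tau g(X_{\tau'}(y),\tau')\,d\tau' .
\end{equation}

\begin{lemma}\label{transport}
Let $\mu$ be a bounded solution of $\partial_t\mu+\dv(\mu b)=0$ in $B_R\times I$, and let $R_1<R$. For every $\tau\in I$, we have $\mu(X_\tau(y),\tau)=\mu(y,s)$ for almost every $y$ whose trajectory stays in $B_{R_1}$.
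\end{lemma}

\begin{proof}
Apply \eqref{duhamel} to $\theta=\chi\mu$ and $g=\mu\,b\cdot\nabla\chi$, where $\chi\in C_0^\infty(B_R)$ equals $1$ on $B_{R_1}$.
\end{proof}

The last lemma combines the Lipschitz estimate of \cite{CDL} with Whitney's extension.

\begin{lemma}\label{flow}
Let $h\le1$, $\eta=h^{1/8}$ and $\|b\|_{L^2(I;H^1)}\le C\sqrt h$. There are a set $G$ with $|\R^3\setminus G|\le Ch^{7/4}$ and maps $\Phi_\tau=\mathrm{id}+\psi(\cdot,\tau)$ such that $\Phi_s=\mathrm{id}$, $\Phi_\tau=X_\tau$ on $G$ for all $\tau\in I$, and
\begin{equation}\label{psi}
\sup_\tau\|\nabla\psi(\cdot,\tau)\|_\infty\le C\eta,\qquad \sup_y\|\partial_t\psi(y,\cdot)\|_{L^2(I)}\le\eta .
\end{equation}
In particular $|\psi|\le\sqrt h$.
\end{lemma}

\begin{proof}
Let $m(\cdot,\tau)$ be the Hardy-Littlewood maximal function of $|\nabla b(\cdot,\tau)|$. For almost every $\tau$, and for $x,x'$ outside a null set,
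\[
|b(x,\tau)-b(x',\tau)|\le C|x-x'|\big(m(x,\tau)+m(x',\tau)\big).
\]
Almost every trajectory is an integral curve that avoids this null set at almost every time. Let $G$ be the set of starting points of such trajectories for which
\[
\int_Im(X_\tau(y),\tau)\,d\tau\le\eta,\qquad \Big(\int_I|b(X_\tau(y),\tau)|^2d\tau\Big)^{1/2}\le\eta .
\]
The flow preserves measure. By Minkowski's inequality, the first quantity has norm at most $Ch$ in $L^2_y$, and the second has norm at most $C\sqrt h$ in $L^6_y$. Thus
\[
|\R^3\setminus G|\le C(h^2\eta^{-2}+h^3\eta^{-6})\le Ch^{7/4}.
\]

Put $\xi(y,\tau)=X_\tau(y)-y$. For $y,y'\in G$, Gronwall's inequality gives $|X_\tau(y)-X_\tau(y')|\le e^{C\eta}|y-y'|$, and then
\[
|\xi(y,\tau)-\xi(y',\tau)|\le C\eta|y-y'| .
\]
So $\xi$ extends to $\overline G$ by continuity and satisfies the bounds \eqref{psi} there. Let $\psi(\cdot,\tau)$ be its Whitney extension \cite[Chapter VI, Theorem 3]{Stein}. Off $\overline G$ it equals $\sum_j\varphi_j(y)\xi(y_j,\tau)$, where the partition of unity $\varphi_j$ and the points $y_j\in\overline G$ depend only on $G$. The extension increases the Lipschitz norm by at most an absolute factor. It preserves the second bound in \eqref{psi} by convexity.
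\end{proof}

\section{Proof of Theorem \ref{eps}}

In this section $(\mu,u,p)$ is a suitable weak solution in $Q_1$, with $\nabla u\in L^2(Q_1)$ and
\begin{equation}\label{normal}
\sup_{|t|<1}\|u(t)\|_{L^2(B_1)}\le1,\qquad \|p\|_{L^{3/2}(Q_1)}\le1 .
\end{equation}
Let $\mathcal T$ be the set of Lebesgue points $s$ of the map $t\mapsto u(t)\in L^2(B_1)$ at which $u(s)\in H^1(B_1)$. It has full measure. By \eqref{lei} and weak continuity, for $s\in\mathcal T$, $s<t<1$ and $0\le\phi\in C_0^\infty(B_1)$,
\begin{equation}\label{lei2}
\Big[\frac12\int\phi|u|^2\Big]_s^t\le\int_s^t\!\!\int\Big(\frac{|u|^2}2+p\Big)u\cdot\nabla\phi-2\mu Du:\nabla(\phi u).
\end{equation}

\subsection{A priori estimates}
For $s\in\mathcal T$, $s<t<1$ and $\frac12\le R\le1$, define
\[
A(s,t;R)=\Big(\frac1{t-s}\int_s^t\!\!\int_{B_R}|\nabla u|^2\Big)^{1/2},\qquad M(s;R)=\inf N(\nu,v).
\]
The infimum is over all admissible $\nu$ and all $v\in H^1_\sigma$ that agree with $\mu(s)$ and $u(s)$ on $B_R$. By Lemma \ref{ext},
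\begin{equation}\label{M}
\Lambda^{-1/2}\|\nabla u(s)\|_{L^2(B_R)}\le M(s;R)\le C\|u(s)\|_{H^1(B_R)} .
\end{equation}

\begin{theorem}\label{key}
There are positive constants $\alpha$, $C_1$ and $h_0<\frac12$, depending only on $\Lambda$, with the following property. Let $s\in\mathcal T$ and $t=s+h<1$, where $0<h\le h_0$. Put $\ell=(\log h)^{-2}$, and let $R\le1$ and $R'=R-3\ell\ge\frac12$. If
\begin{equation}\label{boot}
A(s,t;R)\le1,\qquad M(s;R)\le\tfrac12,
\end{equation}
then there is $s'\in\mathcal T$ with $h/4<t-s'<h/2$ such that
\begin{equation}\label{gain}
M(s';R')\le M(s;R)+C_1h^\alpha,\qquad A(s',t;R')\le\sqrt\Lambda\,M(s;R)+C_1h^\alpha .
\end{equation}
\end{theorem}

It is essential that no constant multiplies $M(s;R)$ in the first inequality, since it will be iterated infinitely often.

We assume the hypotheses of Theorem \ref{key} throughout this subsection, with $h_0$ as small as needed. Put $I=[s,t]$ and $B^j=B_{R-j\ell}$ for $0\le j\le3$. Time integrals are over $I$ unless indicated. We write $a\ls a'$ when $a\le C|\log h|^Ca'$, so that powers of $\ell^{-1}$ need not be displayed.

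Choose a pair $(\nu_0,v)$ as in the definition of $M(s;R)$, with
\[
N_0:=N(\nu_0,v)\le M(s;R)+h\le1 .
\]
By \eqref{normal} and \eqref{boot},
\begin{equation}\label{uH1}
\|u\|_{L^2(I;H^1(B^0))}\le\sqrt{2h}.
\end{equation}
We may thus apply Lemma \ref{flow} to $b=\mathcal E_Ru$. For small $h$, each $\Phi_\tau$ is a bi-Lipschitz homeomorphism of $\R^3$, and its differential and Jacobian differ from those of the identity by $O(\eta)$. Define
\[
\nu(\tau)=\nu_0\circ\Phi_\tau^{-1},\qquad Z_\tau=\{x\in B^2:\ \mu(x,\tau)\ne\nu(x,\tau)\}.
\]
If $x=\Phi_\tau(y)\in B^2$ with $y\in G$, the trajectory of $y$ stays within $2\sqrt h\le\ell$ of $x$, and hence in $B^1$. By Lemma \ref{transport}, $Z_\tau$ is contained in $\Phi_\tau(\R^3\setminus G)$ up to a null set. Therefore
\begin{equation}\label{Z}
|Z_\tau|\le Ch^{7/4}\qquad\text{for every }\tau\in I.
\end{equation}
Finally let $\gamma=\kappa/8$, with $\kappa$ from Lemma \ref{meyers}. Note that $\gamma\le\frac1{32}$.

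\begin{lemma}[The frozen problem]\label{frozen}
There are $z\in H^1(I;L^2_\sigma)\cap L^\infty(I;H^1_\sigma)$ and a function $\Pi$ such that, for all $\tau\in I$,
\begin{gather}
\|z(s)-v\|_2\le Ch^{1/2+\gamma},\qquad\|z(\tau)-v\|_2\le Ch^{1/2},\qquad\|\Pi(\tau)\|_2\le C,\label{z1}\\
N(\nu(\tau),z(\tau))\le N_0+Ch^\gamma,\qquad\|\nabla z(\tau)\|_{L^2(Z_\tau)}\le Ch^\gamma .\label{z2}
\end{gather}
Moreover, for all $w\in L^2(I;H^1(\R^3))$,
\begin{equation}\label{z3}
\Big|\iint\partial_tz\cdot w+2\nu Dz:\nabla w-\Pi\dv w\Big|\le Ch^\gamma\big(\|w\|_{L^2L^2}+h^{1/2}\|\nabla w\|_{L^2L^2}\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $L$ be the nonnegative self-adjoint operator on $L^2_\sigma$ whose quadratic form is $N(\nu_0,\cdot)^2$. Put $\delta=h^{13/12}$ and $W(\tau)=e^{-(\tau-s+\delta)L}v$. Then
\begin{equation}\label{W}
\partial_tW-\dv(2\nu_0DW)+\nabla\Pi_0=0,\qquad \Pi_0=\Delta^{-1}\dv\dv(2\nu_0DW).
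\end{equation}
Since $\|L^{1/2}v\|_2=N_0\le1$, the spectral theorem gives
\begin{gather*}
N(\nu_0,W)\le N_0,\qquad\|W(s)-v\|_2\le\delta^{1/2},\qquad\|\partial_tW\|_{L^2L^2}\le1,\\
\|LW\|_2\le\delta^{-1/2},\qquad\|\nabla\partial_tW(\tau)\|_2\le C(\tau-s+\delta)^{-1}.
\end{gather*}
In particular $\|\Pi_0\|_2\le C$. Integrating the last bound in time, we find
\begin{equation}\label{supW}
\big\|\sup_{\tau\in I}|\nabla W(\cdot,\tau)|\big\|_2\le C|\log h| .
\end{equation}
Lemma \ref{meyers} gives $\|\nabla W\|_q\le C\delta^{-3\kappa/2}$. By H\"older's inequality and \eqref{Z},
\begin{equation}\label{Wbad}
\|\nabla W(\tau)\|_{L^2(\Phi_\tau^{-1}Z_\tau)}\le Ch^{7\kappa/4}\delta^{-3\kappa/2}=Ch^\gamma .
\end{equation}

We set
\[
z(\tau)=\PP\big(W(\tau)\circ\Phi_\tau^{-1}\big),\qquad\Pi(\tau)=\Pi_0(\tau)\circ\Phi_\tau^{-1}.
\]
The projection has little effect. Indeed, for $f\in L^2_\sigma$ and $f\in H^1_\sigma$ respectively, and $\Phi=\Phi_\tau$,
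\begin{equation}\label{proj}
\|(1-\PP)(f\circ\Phi^{-1})\|_2\le C\eta\|f\|_2,\qquad
\|\nabla(1-\PP)(f\circ\Phi^{-1})\|_2\le C\eta\|\nabla f\|_2 .
\end{equation}
For the first bound, let $\chi\in C_0^\infty$. After a change of variables, $\int(f\circ\Phi^{-1})\cdot\nabla\chi$ differs from $\int f\cdot\nabla(\chi\circ\Phi)=0$ by at most $C\eta\|f\|_2\|\nabla\chi\|_2$. For the second, the left side equals $\|\dv(f\circ\Phi^{-1})\|_2$, and we use the chain rule and $\dv f=0$. It follows that
\begin{equation}\label{gradz}
\|\nabla z-(\nabla W)\circ\Phi^{-1}\|_2\le C\eta .
\end{equation}
Together with \eqref{Wbad} and a change of variables, this proves \eqref{z2}.

If $\psi$ is smooth, then
\[
\partial_t(W\circ\Phi^{-1})-(\partial_tW)\circ\Phi^{-1}=-\big(\nabla W(\nabla\Phi)^{-1}\partial_t\psi\big)\circ\Phi^{-1}.
\]
Integrating first in time and using \eqref{psi} and \eqref{supW}, we bound the right side in $L^2L^2$ by $C\eta|\log h|$. This bound on the left side extends to our $\psi$ by mollification in space and time, which preserves \eqref{psi}. With \eqref{proj}, we obtain
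\begin{equation}\label{dtz}
\|\partial_tz-(\partial_tW)\circ\Phi^{-1}\|_{L^2L^2}\le C\eta|\log h|\le Ch^\gamma .
\end{equation}
Hence $\|\partial_tz\|_{L^2L^2}\le C$. Since $z(s)=W(s)$ and $\delta^{1/2}\le h^{1/2+\gamma}$, \eqref{z1} follows.

Finally, test \eqref{W} with $w\circ\Phi$ and change variables by $x=\Phi_\tau(y)$. The Jacobian and the chain rule produce errors bounded by
\[
C\eta\int_I\big(\|\partial_tW\|_2\|w\|_2+\|\nabla w\|_2\big)\,d\tau .
\]
Then \eqref{gradz} and \eqref{dtz} give \eqref{z3}.
\end{proof}

We now split the pressure in $B^0$. Put
\[
\Sigma=\mathbf 1_{B^0}(2\mu Du-u\otimes u),\qquad p_1=\Delta^{-1}\dv\dv\Sigma,\qquad p_2=p-p_1 .
\]
For almost every time, $p_2$ is harmonic in $B^0$. We define
\[
\Theta(\tau)=-\int_s^\tau p_2\,d\tau',\qquad e=u-z-\nabla\Theta .
\]
The field $e$ is divergence free in $B^0$, and $e(s)=v-z(s)$ there.

\begin{lemma}[Rough bounds]\label{rough}
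We have
\begin{equation}\label{press}
\|p_1\|_{L^{4/3}L^2}\le Ch^{3/4},\qquad\sup_{\tau\in I}\|\nabla\Theta(\tau)\|_{C^1(B^1)}\ls h^{1/3}.
\end{equation}
With space norms taken over $B^2$,
\begin{equation}\label{erough}
\begin{gathered}
\|e\|_{L^2H^1}\ls h^{1/2},\qquad\|e\|_{L^4L^2}\ls h^{3/4},\qquad\|e\|_{L^2L^2}\ls h,\\
\|e\|_{L^2L^3}\ls h^{3/4},\qquad\|e\|_{L^4L^3}\ls h^{1/4}.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
On $B^0$ we have $\|u\|_{L^4}^2\le C\|u\|_{H^1}^{3/2}$, by \eqref{normal} and interpolation. So \eqref{uH1} gives $\|\Sigma\|_{L^{4/3}L^2}\le Ch^{3/4}$, and the same bound holds for $p_1$. In particular $\Sigma$ and $p_1$ have norm at most $Ch$ in $L^1L^2$. By \eqref{normal}, $\|p_2\|_{L^1(B^0\times I)}\le Ch^{1/3}$. The interior estimates for harmonic functions complete the proof of \eqref{press}.

Let $\tilde u=u-v-\nabla\Theta$. In $B^0$ it satisfies
\[
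\partial_t\tilde u=\dv\Sigma-\nabla p_1,\qquad\tilde u(s)=0 .
\]
On $B^1$ we have $\|\tilde u\|_{L^\infty L^2}\ls1$ and $\|\tilde u\|_{L^2H^1}\ls h^{1/2}$, because $v=u(s)$ there and $\|\nabla v\|_2\le C$. Take $0\le\chi\in C_0^\infty(B^1)$ with $\chi=1$ on $B^2$ and $|\nabla\chi|\le C/\ell$. Testing the equation on $(s,\tau)$ with the fixed function $\chi\tilde u(\tau)$, we get for almost every $\tau$
\[
\|\tilde u(\tau)\|_{L^2(B^2)}^2\ls h\,\|\tilde u(\tau)\|_{H^1(B^1)} .
\]
Squaring and integrating gives $\|\tilde u\|_{L^4L^2}\ls h^{3/4}$ on $B^2$.

Since $e=\tilde u+(v-z)$, \eqref{z1} and \eqref{z2} yield the first two bounds in \eqref{erough}, and also $\|e\|_{L^\infty L^2}\ls1$. The other three follow from H\"older's inequality in time and $\|e\|_{L^3}^2\le C\|e\|_{L^2}\|e\|_{H^1}$.
\end{proof}

The first bound in \eqref{erough} has the same order as \eqref{uH1}. The local energy inequality improves it by a power of $h$.

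\begin{lemma}[The $L^2$ estimate for the remainder]\label{remainder}
With $\alpha=\gamma/4$,
\begin{equation}\label{esmall}
\|e\|_{L^2(I;H^1(B^3))}\le Ch^{1/2+\alpha}.
\end{equation}
\end{lemma}

\begin{proof}
Take $\zeta\in C_0^\infty(B^2)$ with $0\le\zeta\le1$, $\zeta=1$ on $B^3$ and $|\nabla\zeta|\le C/\ell$. Put $\phi=\zeta^2$ and $U=z+\nabla\Theta$. On $B^1$, the field $U$ is divergence free and belongs to $W^{1,1}(I;L^2)\cap L^\infty(I;H^1)$. Since $u\otimes u\in L^{4/3}L^2$ and $p\in L^{3/2}$, mollification of $U$ justifies testing the momentum equation with $\phi U$:
\[
\Big[\int\phi\,u\cdot U\Big]_s^t=\iint\phi\,u\cdot\partial_tU+(u\otimes u-2\mu Du):\nabla(\phi U)+p\,U\cdot\nabla\phi .
\]
Subtract this from \eqref{lei2} and add $[\frac12\int\phi|U|^2]_s^t=\iint\phi\,U\cdot\partial_tU$. Using $\int\phi(u\cdot\nabla U)\cdot U=-\frac12\int|U|^2u\cdot\nabla\phi$, we obtain
\begin{align*}
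\Big[\frac12\int\phi|e|^2\Big]_s^t\le{}&\iint\Big(\frac{|e|^2}2u+pe\Big)\cdot\nabla\phi-2\mu Du:\nabla(\phi e)\\
&-\iint\phi\,(\partial_tU+u\cdot\nabla U)\cdot e .
\end{align*}
Here $\partial_tU=\partial_tz-\nabla p_2$, and $\int\phi\nabla p_2\cdot e=-\int p_2\,e\cdot\nabla\phi$. So the harmonic pressure cancels. Substituting $Du=De+Dz+\nabla^2\Theta$, we arrive at
\[
\iint2\mu\phi|De|^2\le\frac12\|z(s)-v\|_2^2+J_1+J_2+J_3+J_4,
\]
where
\begin{align*}
J_1&=\iint\Big(\frac{|e|^2}2u+(p_1-\Pi)e-2\mu(De)e\Big)\cdot\nabla\phi,\\
J_2&=-\iint\phi\,(u\cdot\nabla U)\cdot e,\\
J_3&=-\iint\big(2\mu\nabla^2\Theta+2(\mu-\nu)Dz\big):\nabla(\phi e),\\
J_4&=-\iint\partial_tz\cdot\phi e+2\nu Dz:\nabla(\phi e)-\Pi\dv(\phi e).
\end{align*}

All norms below are over $B^2\times I$. By \eqref{uH1} and Lemmas \ref{frozen} and \ref{rough},
\begin{align*}
|J_1|&\ls\|u\|_{L^2L^6}\|e\|_{L^4L^2}\|e\|_{L^4L^3}+\|p_1-\Pi\|_{L^{4/3}L^2}\|e\|_{L^4L^2}\\
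&\qquad+\|\nabla e\|_{L^2L^2}\|e\|_{L^2L^2}\ls h^{3/2},\\
|J_2|&\le\|u\|_{L^2L^6}\|\nabla U\|_{L^\infty L^2}\|e\|_{L^2L^3}\ls h^{5/4}.
\end{align*}
In $B^2$, the function $\mu-\nu$ vanishes outside $Z_\tau$. So \eqref{z2} and \eqref{press} give
\[
|J_3|\ls(h^{1/3}+h^\gamma)\,h^{1/2}\,\|e\|_{L^2H^1}\ls h^{1+\gamma}.
\]
Next, \eqref{z3} with $w=\phi e$ gives $|J_4|\ls h^{1+\gamma}$. The initial term is at most $Ch^{1+2\gamma}$, by \eqref{z1}. Therefore $\iint\phi|De|^2\ls h^{1+\gamma}$.

Korn's inequality $\|\nabla(\zeta e)\|_2^2\le2\|D(\zeta e)\|_2^2$ and the bound $\|e\|_{L^2L^2}\ls h$ now show that $\|e\|^2_{L^2(I;H^1(B^3))}\ls h^{1+\gamma}$. Halving $\gamma$ absorbs the logarithms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Recall that $B^3=B_{R'}$. By \eqref{esmall} there is $s'\in\mathcal T\cap(t-h/2,t-h/4)$ with $\|e(s')\|_{H^1(B^3)}\le Ch^\alpha$. By \eqref{press}, $u(s')-z(s')$ obeys the same bound. Put
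\[
v'=z(s')+\mathcal E_{R'}\big(u(s')-z(s')\big),
\]
and let $\nu'$ equal $\mu(s')$ on $B^3$ and $\nu(s')$ elsewhere. The pair $(\nu',v')$ competes in the definition of $M(s';R')$, and $\nu'=\nu(s')$ outside $Z_{s'}$. By \eqref{z2},
\[
M(s';R')\le N(\nu(s'),z(s'))+C\|\nabla z(s')\|_{L^2(Z_{s'})}+Ch^\alpha\le N_0+Ch^\alpha .
\]
Since $u=z+\nabla\Theta+e$ and $t-s'>h/4$, we also have
\[
A(s',t;R')\le\sup_I\|\nabla z\|_2+Ch^\alpha\le\sqrt\Lambda\,N_0+Ch^\alpha .
\]
As $N_0\le M(s;R)+h$, this proves \eqref{gain}.
\end{proof}

\subsection{Proof of Theorem \ref{eps}}
Choose $h_*\le h_0$, depending only on $\Lambda$, such that
\[
C_1\sum_{k\ge0}(2^{-k}h_*)^\alpha\le\frac1{4\sqrt\Lambda},\qquad 3\sum_{k\ge0}\big(\log(2^{-k}h_*)\big)^{-2}\le\frac14 .
\]
Fix $|t|<\frac12$. We take $\varepsilon\le1$, so that \eqref{normal} holds. There is $s_0\in\mathcal T\cap(t-h_*,t-h_*/2)$ with $\|u(s_0)\|^2_{H^1(B_1)}\le C\varepsilon/h_*$. By \eqref{M}, if $\varepsilon$ is small in terms of $\Lambda$, then
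\[
A(s_0,t;1)\le1,\qquad M(s_0;1)\le\frac1{4\sqrt\Lambda}.
\]

Starting from $s_0$ and $R_0=1$, we apply Theorem \ref{key} repeatedly. This produces times $s_k$ with $0<t-s_k\le2^{-k}h_*$ and radii $R_k\ge\frac34$. By induction, \eqref{gain} and the choice of $h_*$ give, for all $k\ge1$,
\[
M(s_k;R_k)\le\frac1{2\sqrt\Lambda},\qquad A(s_k,t;R_k)\le\frac34 .
\]
So \eqref{boot} holds at each step and the process never stops. By \eqref{M}, $\|\nabla u(s_k)\|_{L^2(B_{1/2})}\le\frac12$ for all $k$. Since $u(s_k)$ converges weakly to $u(t)$ in $L^2(B_1)$, the same bound holds at time $t$. \qed

\section{Proofs of Theorems \ref{main} and \ref{cauchy}}

\subsection{Proof of Theorem \ref{main}}
The passage from \eqref{crit} to a single scale follows \cite{CKN,LS}, with an additional viscous term in the pressure. Place the point at the origin and let $[f]_r$ denote the mean of $f$ over $B_r$. Define
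\begin{gather*}
K(r)=\frac1r\sup_{|t|<r^2}\int_{B_r}|u|^2,\qquad E(r)=\frac1r\iint_{Q_r}|\nabla u|^2,\\
F(r)=\frac1{r^2}\iint_{Q_r}|u|^3,\qquad P(r)=\frac1{r^2}\iint_{Q_r}|p-[p]_r|^{3/2}.
\end{gather*}
For $0<\theta\le\frac12$, with the right sides evaluated at $r$, we claim that
\begin{align}
F(\theta r)&\le C\big(\theta^3K^{3/2}+\theta^{-2}K^{3/4}E^{3/4}\big),\label{F}\\
P(\theta r)&\le C\big(\theta^{5/2}P+\theta^{-2}(1+K^{3/4})E^{3/4}\big),\label{P}\\
K(r/2)&\le C\big(F^{2/3}+P^{4/3}+KE\big).\label{K}
\end{align}

By scaling we may take $r=1$. Let $\bar u=u-[u]_1$. The Sobolev-Poincar\'e inequality gives $\iint_{Q_1}|\bar u|^3\le CK^{3/4}E^{3/4}$. Since $|[u]_1|\le CK^{1/2}$, this proves \eqref{F}.

In $B_1$, the pressure is the sum of
\[
\Delta^{-1}\dv\dv\big(\mathbf 1_{B_1}(2\mu Du-\bar u\otimes\bar u)\big)
\]
and a harmonic function. By the Calder\'on-Zygmund theorem, the $\frac32$-th power of the first part has integral at most $C(1+K^{3/4})E^{3/4}$. The gradient estimate for the harmonic part then gives \eqref{P}.

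For \eqref{K}, test \eqref{lei} with the square of a cut-off function. The viscous flux is absorbed by the dissipation, at the cost of $C\iint|u|^2\le CF^{2/3}$. In the other fluxes we may subtract the means of $p$ and $|u|^2$. As
\[
\big\||u|^2-[|u|^2]_1\big\|_{L^{3/2}(B_1)}\le C\|u\|_{L^2(B_1)}\|\nabla u\|_{L^2(B_1)},
\]
these fluxes are bounded by $CF^{1/3}(P^{2/3}+K^{1/2}E^{1/2})$. Young's inequality gives \eqref{K}.

Now assume \eqref{crit} with $\varepsilon_1\le1$, so that $E(r)\le\varepsilon_1$ for all $r\le r_0$. Let $Y=K^{3/2}+P^2$ and $\theta\le\frac14$. Apply \eqref{K} at the radius $2\theta r$, and then \eqref{F}, \eqref{P} and the trivial bound $(KE)(2\theta r)\le\theta^{-2}(KE)(r)$. This yields
\[
Y(\theta r)\le C\theta^3Y(r)+C\theta^{-4}\varepsilon_1^{3/4}\big(1+Y(r)\big).
\]
Choosing first $\theta$ and then $\varepsilon_1$, we get $Y(\theta r)\le\frac12Y(r)+C\varepsilon_1^{3/4}$. Hence
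\[
\limsup_{k\to\infty}Y(\theta^kr_0)\le C\varepsilon_1^{3/4}.
\]
If $\varepsilon_1$ is small enough, there is therefore a radius $r$ with $K(r)+E(r)\le\varepsilon$ and $P(r)\le1$. Subtracting $[p]_r$ from $p$ affects neither \eqref{ns} nor \eqref{lei}. After rescaling, Theorem \ref{eps} shows that the origin is regular.

Let $S'\subset S$ be compact, and let $\mathcal U$ be an open neighborhood of $S'$ with compact closure in $\mathcal O$. Each point of $S'$ is the center of arbitrarily small cylinders $Q_r\subset\mathcal U$ with $\iint_{Q_r}|\nabla u|^2\ge\varepsilon_1r/2$. Vitali's covering lemma gives
\[
\mathcal P^1(S')\le C\varepsilon_1^{-1}\iint_{\mathcal U}|\nabla u|^2<\infty .
\]
Thus $S'$ has Lebesgue measure zero, and shrinking $\mathcal U$ gives $\mathcal P^1(S')=0$. \qed

\subsection{Proof of Theorem \ref{cauchy}}
We use the retarded mollification of \cite{CKN}. Let $b_n(t)$ be the spatial mollification of $u_n(t-1/n)$ at scale $1/n$, with $b_n=0$ for $t<1/n$. Let $\mu_n$ be the transport of $\mu_0$ by $b_n$, and let $u_n$ solve
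\[
\partial_tu_n+b_n\cdot\nabla u_n-\dv(2\mu_nDu_n)+\nabla p_n=0,\qquad\dv u_n=0,\qquad u_n(0)=u_0 .
\]
On successive intervals of length $1/n$, this is a linear problem with bounded measurable coefficients. It has a solution $u_n\in C_tL^2_\sigma\cap L^2_tH^1_\sigma$ with $\partial_tu_n\in L^2_tH^{-1}$ and
\[
p_n=\Delta^{-1}\dv\dv(2\mu_nDu_n-u_n\otimes b_n)\in L^2_tL^2_x .
\]
Testing shows that it satisfies the global and local energy equalities, with $b_n$ as the advecting field.

Consequently $u_n$ and $b_n$ are bounded in $L^\infty L^2\cap L^2\dot H^1$, hence in $L^{10/3}$, and $p_n$ is bounded in $L^2+L^{5/3}$. By the Aubin-Lions lemma, along a subsequence both $u_n$ and $b_n$ converge in $L^3_{loc}$ to the same field $u$. By the stability theorem of \cite{DL}, $\mu_n$ converges in $L^r_{loc}$, for all $r<\infty$, to the transport $\mu$ of $\mu_0$ by $u$. Hence $\mu_nDu_n$ and $\sqrt{\mu_n}Du_n$ converge weakly in $L^2$ to $\mu Du$ and $\sqrt\mu Du$.

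We can thus pass to the limit in the equations and in the energy fluxes, and the dissipation is lower semicontinuous. The limit is a suitable weak solution with
\begin{equation}\label{pglobal}
p=\Delta^{-1}\dv\dv(2\mu Du-u\otimes u).
\end{equation}
It satisfies the global energy inequality. So $u(t)\to u_0$ strongly in $L^2$ as $t\to0$, and \eqref{lei2} holds with $s=0$.

Now assume \eqref{morrey}. We use uniformly local energy estimates, as in \cite{LR,JS}. The quantities
\[
a(t)=\sup_x\sup_{\tau\le t}\int_{B_1(x)}|u(\tau)|^2,\qquad d(t)=\sup_x\int_0^t\!\!\int_{B_1(x)}|\nabla u|^2
\]
are finite. By interpolation,
\[
c(t):=\sup_x\int_0^t\!\!\int_{B_1(x)}|u|^3\le Cd(t)^{3/4}\Big(\int_0^ta^3\Big)^{1/4}+C\int_0^ta^{3/2}.
\]
In \eqref{pglobal}, treat the contribution of $B_4(x)$ by the Calder\'on-Zygmund theorem. For the rest, use that the gradient of the kernel is $O(|y|^{-4})$ and sum over unit balls. This shows that on $B_2(x)\times(0,t)$, up to a function of time, $p$ is the sum of a term of norm at most $Cd^{1/2}$ in $L^2$ and a term of norm at most $Cc^{2/3}$ in $L^{3/2}$.

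Apply \eqref{lei2} with $\phi$ supported in $B_2(x)$ and equal to $1$ on $B_1(x)$, and use Korn's inequality on $B_1(x)$. We get
\[
a(t)+d(t)\le C\Big(\varepsilon_2+\int_0^ta+d(t)^{1/2}\Big(\int_0^ta\Big)^{1/2}+c(t)\Big).
\]
By Young's inequality, $a(t)+d(t)\le C\varepsilon_2+C\int_0^t(a+a^3)$. For small $\varepsilon_2$, Gronwall's inequality gives $a(2)+d(2)\le C\varepsilon_2$.

Theorem \ref{eps} therefore applies in $Q_1(x,1)$ for every $x$, and all points at time $1$ are regular. Condition \eqref{morrey} is scale invariant, so the same holds at every positive time. \qed

\subsection{Variable density}
Consider the equations for a fluid of density $\rho$ and constant viscosity,
\begin{equation}\label{ins}
\partial_t\rho+\dv(\rho u)=0,\quad\partial_t(\rho u)+\dv(\rho u\otimes u)-\Delta u+\nabla p=0,\quad\dv u=0 .
\end{equation}
Suitable weak solutions are defined as before, with $\mu=1$ and with $\rho|u|^2$ in place of $|u|^2$ in \eqref{lei}.

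\begin{proposition}\label{density}
For each $\delta\in(0,1)$, system \eqref{ins} has a suitable weak solution in $\R^3\times(-1,1)$ with $|\rho-1|\le\delta$ whose singular set contains a plane.
\end{proposition}

\begin{proof}
Take a periodic function $\rho=\rho(x_2)$ with $|\rho-1|\le\delta$ and $1/\rho\notin H^{1/4}(\mathbb T)$. For $g\in L^{3/2}(-\frac12,0)$, extended by zero, let $U(x_2,t)$ be the periodic solution of
\[
\rho\,\partial_tU-\partial_2^2U=g(t),\qquad U(-1)=0 .
\]
Then $U\in C_tL^2\cap L^2_tH^1$. The fields $u=(U,0,0)$ and $p=-g(t)x_1$ solve \eqref{ins}, and they satisfy the local energy equality.

Suppose that $U\in L^\infty(-1,\frac12;H^1(\mathbb T))$ for every $g$. The closed graph theorem then gives $\|U(0)\|_{H^1}\le C_\rho\|g\|_{L^{3/2}}$. Let $L=-\rho^{-1}\partial_2^2$, which is self-adjoint on $L^2(\rho\,dx_2)$. For $g=k\mathbf 1_{(-1/k,0)}$ with $k\ge2$, we have
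\[
U(0)=kL^{-1}(1-e^{-L/k})\rho^{-1},\qquad\|g\|_{L^{3/2}}=k^{1/3}.
\]
It follows that $\|\mathbf 1_{[k,2k]}(L)\rho^{-1}\|_{L^2}\le C_\rho k^{-1/6}$. Summing over dyadic $k$ puts $\rho^{-1}$ in the domain of $L^{1/8}$, which is $[L^2,H^1]_{1/4}=H^{1/4}$. This is a contradiction.

So $U\notin L^\infty(-1,\frac12;H^1(\mathbb T))$ for some $g$. By compactness, there is a point $(x_2^*,t^*)$ with $|t^*|\le\frac12$ in no neighborhood of which $\partial_2U$ belongs to $L^\infty_tL^2_x$. The whole plane $\{x_2=x_2^*,\ t=t^*\}$ is singular.
\end{proof}

The velocity in this example is bounded. It therefore does not exclude a partial regularity theorem for \eqref{ins} with a different notion of regular point.

\begin{thebibliography}{99}

\bibitem{CKN} L. Caffarelli, R. Kohn, L. Nirenberg, Partial regularity of suitable weak solutions of the Navier-Stokes equations, Comm. Pure Appl. Math. 35 (1982), 771--831.

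\bibitem{CHW} W. Craig, X. Huang, Y. Wang, Global wellposedness for the 3D inhomogeneous incompressible Navier-Stokes equations, J. Math. Fluid Mech. 15 (2013), 747--758.

\bibitem{CDL} G. Crippa, C. De Lellis, Estimates and regularity results for the DiPerna-Lions flow, J. Reine Angew. Math. 616 (2008), 15--46.

\bibitem{Des} B. Desjardins, Regularity results for two-dimensional flows of multiphase viscous fluids, Arch. Rational Mech. Anal. 137 (1997), 135--158.

\bibitem{DL} R. J. DiPerna, P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, Invent. Math. 98 (1989), 511--547.

\bibitem{Galdi} G. P. Galdi, An Introduction to the Mathematical Theory of the Navier-Stokes Equations, 2nd ed., Springer, 2011.

\bibitem{GG} F. Gancedo, E. Garc\'ia-Ju\'arez, Global regularity of 2D Navier-Stokes free boundary with small viscosity contrast, arXiv:2109.08764.

\bibitem{HLL} C. He, J. Li, B. L\"u, On the Cauchy problem of 3D nonhomogeneous Navier-Stokes equations with density-dependent viscosity and vacuum, arXiv:1709.05608.

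\bibitem{HW} X. Huang, Y. Wang, Global strong solution of 3D inhomogeneous Navier-Stokes equations with density-dependent viscosity, J. Differential Equations 259 (2015), 1606--1627.

\bibitem{JS} H. Jia, V. \v Sver\'ak, Local-in-space estimates near initial time for weak solutions of the Navier-Stokes equations and forward self-similar solutions, Invent. Math. 196 (2014), 233--265.

\bibitem{LS} O. A. Ladyzhenskaya, G. A. Seregin, On partial regularity of suitable weak solutions to the three-dimensional Navier-Stokes equations, J. Math. Fluid Mech. 1 (1999), 356--387.

\bibitem{LR} P. G. Lemari\'e-Rieusset, Recent Developments in the Navier-Stokes Problem, Chapman \& Hall/CRC, 2002.

\bibitem{LZ} X. Liao, R. Zimmermann, Global-in-time well-posedness for the two-dimensional incompressible Navier-Stokes equations with freely transported viscosity coefficient, arXiv:2409.06517.

\bibitem{Lin} F. Lin, A new proof of the Caffarelli-Kohn-Nirenberg theorem, Comm. Pure Appl. Math. 51 (1998), 241--257.

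\bibitem{Lions} P.-L. Lions, Mathematical Topics in Fluid Mechanics, Vol. 1: Incompressible Models, Oxford University Press, 1996.

\bibitem{Meyers} N. G. Meyers, An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations, Ann. Scuola Norm. Sup. Pisa 17 (1963), 189--206.

\bibitem{Mooney} C. Mooney, Finite time blowup for parabolic systems in two dimensions, Arch. Ration. Mech. Anal. 223 (2017), 1039--1055.

\bibitem{PZ} M. Paicu, P. Zhang, Striated regularity of 2-D inhomogeneous incompressible Navier-Stokes system with variable viscosity, arXiv:1711.04490.

\bibitem{PW} Y. Peng, H. Wang, On regularity and stability results of global weak solutions to two-dimensional Navier-Stokes equations with density-dependent viscosity and vacuum, arXiv:2611.12759.

\bibitem{Serrin} J. Serrin, On the interior regularity of weak solutions of the Navier-Stokes equations, Arch. Rational Mech. Anal. 9 (1962), 187--195.

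\bibitem{Stein} E. M. Stein, Singular Integrals and Differentiability Properties of Functions, Princeton University Press, 1970.

\bibitem{Wolf} J. Wolf, On the local regularity of suitable weak solutions to the generalized Navier-Stokes equations, Ann. Univ. Ferrara 61 (2015), 149--171.

\end{thebibliography}

\end{document}
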